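\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{mathtools,amssymb,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\wS}{\widetilde\Sigma}
\newcommand{\wt}{\widetilde}
\newcommand{\cS}{\mathcal S}
\newcommand{\cC}{\mathcal C}
\newcommand{\cT}{\mathcal T}
\newcommand{\cF}{\mathcal F}
\newcommand{\fm}{\mathfrak m}
\DeclareMathOperator{\crn}{cr}
\DeclareMathOperator{\len}{length}
\DeclareMathOperator{\Leb}{Leb}

\title{Counting closed geodesics with bounded crossing number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
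The crossing number of a closed geodesic on a closed hyperbolic surface of genus $g$ is the largest number of its lifts that cross pairwise. We prove that the number of closed geodesics of crossing number at most $k$ and length at most $L$ is asymptotic to a positive multiple of $L^{k(2k+1)(2g-2)}$, and that these geodesics equidistribute in the space of geodesic currents. The case $k=1$ is Mirzakhani's count of simple closed geodesics. For larger $k$, multi-foliations of $1/2k$-translation surfaces take the place of measured foliations.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper extends Mirzakhani's count of simple closed geodesics to the curves that replace them in higher rank. Let $\Sigma$ be a closed oriented hyperbolic surface of genus $g\geq 2$. By a \emph{curve} we mean an unoriented primitive closed geodesic. The \emph{crossing number} $\crn(\gamma)$ of a curve is the largest number of lifts of $\gamma$ to the universal cover $\wS$ that cross pairwise. Equivalently, it is the dimension of the cube complex that Sageev's construction \cite{Sag} associates to $\gamma$. We set
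\[
\cS_k=\{\gamma \mid \crn(\gamma)\le k\}.
\]
Thus $\cS_1$ is the set of simple curves, and every curve belongs to some $\cS_k$.

Bounds on crossings appear in flat geometry and in higher Teichm\"uller theory. Pozzetti and Shi \cite{PS} associate to a $1/n$-translation surface and a direction a \emph{multi-foliation current}, and they build the Liouville currents of all compatible Finsler metrics out of these. For $n=2k$ they show that a multi-foliation current is \emph{$(k+1)$-crossing free}: its support does not contain $k+1$ pairwise crossing geodesics. In particular the cylinder curves of all $1/2k$-translation structures on $\Sigma$ belong to $\cS_k$. Reid \cite{Reid} proves a restriction of the same kind for the currents in the boundary of Hitchin components. Both works suggest that crossing free currents are higher rank measured laminations. It is then natural to ask whether they have train track coordinates, a Thurston measure, and a counting theorem.

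The number of all curves of length at most $L$ grows exponentially \cite{Hub}, while the number of simple ones is asymptotic to a multiple of $L^{6g-6}$ \cite{Mir}. Our main result determines the growth at every intermediate level. Throughout the paper we write
\[
d=k(2k+1)(2g-2).
\]

\begin{thm}\label{thm:count}
For every $k\ge1$ and every filling geodesic current $\nu$ on $\Sigma$ there is a constant $c_k(\nu)\in(0,\infty)$ such that
\[
\#\{\gamma\in\cS_k\mid i(\nu,\gamma)\le L\}\sim c_k(\nu)\,L^{k(2k+1)(2g-2)}\qquad\text{as }L\to\infty .
\]
\end{thm}

Taking for $\nu$ a Liouville current, the theorem counts curves by their length in a hyperbolic metric, in a negatively curved metric, or in one of the Finsler metrics of \cite{PS}. The exponent $d$ is the dimension of the Hitchin component of $\mathrm{Sp}(2k,\R)$, although no representations appear in the proof.

Theorem \ref{thm:count} follows from an equidistribution statement in the space $\cC(\Sigma)$ of geodesic currents.

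\begin{thm}\label{thm:measure}
As $L\to\infty$, the measures $L^{-d}\sum_{\gamma\in\cS_k}\delta_{\gamma/L}$ converge vaguely to a non-zero Radon measure $\fm_k$ on $\cC(\Sigma)$. Moreover:
\begin{enumerate}
\item $\fm_k$ is invariant under the mapping class group and homogeneous of degree $d$.
\item The support of $\fm_k$ consists of $(k+1)$-crossing free currents. It contains the multi-foliation current of every $1/2k$-translation structure whose cone angles all equal $2\pi+\pi/k$, in every direction without saddle connections.
\item If $k\ge2$, then $i(\mu,\mu)>0$ for $\fm_k$-almost every $\mu$.
\end{enumerate}
\end{thm}

The measure $\fm_1$ is a multiple of the Thurston measure \cite{Mir}. For $k\ge 2$, part (3) says that a typical curve of length $L$ in $\cS_k$ has on the order of $L^2$ self-intersections. This is the order of magnitude for a typical unrestricted curve, and yet there are only polynomially many curves in $\cS_k$.

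The main step is the construction of coordinates on $\cS_k$. A curve in $\cS_k$ is carried by a train track that is mapped to $\Sigma$ with self-crossings, and that has $k$ switches over each leaf of a fixed lamination. The terms used in the next statement are recalled in Section \ref{s:tracks}.

\begin{thm}\label{thm:charts}
There are finitely many train tracks $\tau\to\Sigma$, with weight spaces of dimension at most $d$, and a constant $C$, with the following properties.
\begin{enumerate}
\item With finitely many exceptions, every $\gamma\in\cS_k$ is assigned a connected integral weight $w(\gamma)$ on one of these tracks. It represents $\gamma$, and $|w(\gamma)|\le C\len(\gamma)$.
\item On each track of dimension $d$, almost every positive weight has a conical neighborhood in which either all connected integral weights are of the form $w(\gamma)$, or none is.
\end{enumerate}
\end{thm}

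To define $w(\gamma)$ we cut $\Sigma$ into ideal triangles. The lifts of $\gamma$ that cross a side of a triangle are partially ordered by crossing, and we color each of them by its height in this order. The lifts that cross a triangle then determine diagonals of a $3k$-gon, and we prove that no $k+1$ of these diagonals cross pairwise. This gives the bound on the dimension. The bound is attained by perturbations of multi-foliations.

\subsection*{Comparison with other results}
Mirzakhani's theorem has been extended to curves in a fixed mapping class group orbit and to curves with a bounded number of self-intersections, see \cite{ES}. In all these results the exponent is $6g-6$ and the limit measure is a multiple of the Thurston measure. For $k\ge2$ each single orbit is therefore negligible in $\cS_k$. We replace the ergodicity of the mapping class group on measured laminations by the equidistribution theorem of Delecroix--Goujard--Zograf--Zorich \cite{DGZZ1,DGZZ2}, applied on auxiliary surfaces. We obtain neither an error term nor a closed formula for $c_k(\nu)$.

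In rank two and on punctured surfaces, coordinates for webs were constructed by Douglas--Sun \cite{DS} for $\mathrm{SL}_3$ and by Ishibashi--Sun--Yuasa \cite{ISY} for $\mathrm{Sp}_4$. Crossing free sets of diagonals of a polygon are classical in combinatorics \cite{CP,PiS}, and their relation with symplectic invariants is explained in \cite{RW}. Our color classes are Viennot's shadow lines \cite{Vie}, and inequality \eqref{e:exchange} is the path crossing argument of last passage percolation. The angle argument in Lemma \ref{l:perturb} is adapted from \cite{PS}.

\subsection*{Structure of the paper}
Section \ref{s:tracks} collects facts on currents and train tracks. In Section \ref{s:colors} we define the colors and prove the crossing bound in the $3k$-gon. The two parts of Theorem \ref{thm:charts} are proved in Sections \ref{s:coordinates} and \ref{s:admissible}. In Section \ref{s:measure} we construct many curves near a multi-foliation and deduce Theorems \ref{thm:count} and \ref{thm:measure}.

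\section{Geodesic currents and train tracks}\label{s:tracks}

We first fix notation for currents (Section \ref{ss:currents}) and for train tracks that are not embedded in $\Sigma$ (Section \ref{ss:tracks}). In Section \ref{ss:density} we explain why connected weights have a density.

\subsection{Geodesic currents}\label{ss:currents}
Let $\Gamma=\pi_1(\Sigma)$. A \emph{geodesic current} is a $\Gamma$-invariant Radon measure on the space of unoriented geodesics of $\wS$. We identify a curve with the counting measure on its lifts. By \cite{Bon}, the intersection number extends to a continuous bilinear form $i$ on $\cC(\Sigma)$, and the hyperbolic length extends to a continuous function of the form $i(\nu,\cdot)$. A current $\nu$ is \emph{filling} if $i(\nu,\mu)>0$ for all $\mu\ne0$. In this case $\{\mu\mid i(\nu,\mu)\le1\}$ is compact. Since crossing is an open condition, the $(k+1)$-crossing free currents form a closed set.

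\subsection{Train tracks}\label{ss:tracks}

\begin{defn}
A \emph{train track} $\tau$ is a finite graph, whose vertices and edges are called \emph{switches} and \emph{branches}, in which the half-branches at each switch are divided into two sides, each ordered from right to left. A \emph{weight} is a real function on the branches whose sums over the two sides of each switch agree. We denote by $W(\tau)$ the vector space of weights, and by $|w|$ the sum of the values of a positive weight $w$.
\end{defn}

A positive weight $w$ defines an oriented foliated surface: take a band of width $w(b)$ for each branch $b$, and stack the bands at each switch in the given order. If $w$ is integral, the leaves at half-integer positions form a simple multicurve on this surface. We say that $w$ is \emph{connected} if this multicurve has one component.

A \emph{train path} is a path that passes from one side to the other at each switch. For a finite train path $p$, let $w(p)$ be the width of the set of leaves that follow $p$. It is the positive part of a minimum of finitely many linear forms in $w$ with integer coefficients.

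Suppose now that $\tau$ comes with a continuous map to $\Sigma$, and let $\wt\tau\to\wS$ be the pull-back. A \emph{strand} of $w$ is a bi-infinite train path in $\wt\tau$ such that $w(p)>0$ for all its finite subpaths $p$. For integral $w$ the strands are the paths followed by the lifts of the multicurve. A sequence of train paths \emph{converges} to a train path if it eventually contains each of its finite subpaths.

We call a positive weight \emph{generic} if it lies in no proper rational subspace of $W(\tau)$. Almost every positive weight is generic.

\begin{lemma}\label{l:stable}
Let $w_m\to w$ with $w$ generic. Then every limit of strands of $w_m$ is a strand of $w$, and every strand of $w$ is a limit of strands of $w_m$.
\end{lemma}
\begin{proof}
An integral linear form that vanishes at $w$ vanishes identically. So for each finite path $p$ and all large $m$, we have $w_m(p)>0$ if and only if $w(p)>0$.
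\end{proof}

We say that an open cone of positive weights is \emph{taut} if there is $R$ with the following property: each strand of a weight in the cone visits no switch twice, has two distinct endpoints in $\partial\wS$, and stays within distance $R$ of the geodesic joining them. This geodesic then depends continuously and properly on the strand. Pushing forward the measure on strands given by the numbers $w(p)$, we obtain a current $\mu_w$. It is homogeneous and continuous in $w$, and for integral $w$ it is the current of the image of the multicurve in $\Sigma$. Counting the switches near the axis of a periodic strand gives
\begin{equation}\label{e:length}
C^{-1}|w|\le\len(\mu_w)\le C|w|
\end{equation}
for integral $w$, and then for all $w$ in the cone.

\subsection{The density of connected weights}\label{ss:density}
Let $D=\dim W(\tau)$, and normalize the Lebesgue measure by the lattice of integral weights. A set $A$ of integral weights \emph{has density $\rho$} in an open cone $U$ if $L^{-D}\sum_{w\in A}\delta_{w/L}$ converges vaguely on $U$ to $\rho\Leb$.

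A \emph{flat surface} in this subsection is a translation or half-translation surface, possibly with simple poles and marked points. It is \emph{square-tiled} if all its saddle connections have periods in $\Z[i]$.

\begin{thm}[\cite{DGZZ1,DGZZ2}]\label{t:DGZZ}
Let $\mathcal Q$ be a connected component of a stratum of flat surfaces, of complex dimension $D$, and let $B\subset\mathcal Q$ be the set of square-tiled surfaces that consist of a single vertical band of squares. Then $L^{-2D}\sum_{q\in B}\delta_{q/L}$ converges vaguely to a positive multiple of the Lebesgue measure in period coordinates. Here $q/L$ is obtained by dividing the periods by $L$.
\end{thm}

Surfaces with one cylinder are treated in \cite{DGZZ1}, and the restriction to a single band is the one used in \cite{DGZZ2} to count meanders.

Triangulate a flat surface by saddle connections that are not vertical. The \emph{dual track} has a switch on each edge. In each triangle it has two branches, which join the edge of largest horizontal width to the other two. The vertical foliation defines a positive weight $w_0$ on it.

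\begin{cor}\label{c:density}
The connected weights on the dual track have a positive density in a conical neighborhood of $w_0$.
\end{cor}
\begin{proof}
The weights near $w_0$ are the real parts of the period coordinates. A square-tiled surface is a single vertical band exactly when its real part is a connected weight, whatever its imaginary part. So it suffices to apply Theorem \ref{t:DGZZ} to product sets.
\end{proof}

We call a positive weight \emph{minimal} if its foliated surface is connected and all half-leaves are dense. Then every half of a strand passes over every branch.

\begin{prop}\label{p:density}
Let $w$ be a generic weight on a train track with $\dim W(\tau)\ge2$. Then $w$ has an open conical neighborhood $U$ such that one of the following holds:
\begin{enumerate}
\item $U$ contains no connected integral weight;
\item $w$ is minimal, and the connected weights have a positive density in $U$.
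\end{enumerate}
\end{prop}
\begin{proof}
Cut the foliated surface along the finitely many interior leaf segments that join two cusps. The result is the foliated surface of a new track, whose weights embed in $W(\tau)$ as a rational subspace containing $w$. Since $w$ is generic, this subspace is all of $W(\tau)$, and nearby integral weights give the same multicurves on the two tracks. If the new track is disconnected we are in case (1).

Otherwise its surface is not an annulus, as $\dim W(\tau)\ge2$. Collapsing each boundary component to a marked singular point gives a measured foliation without saddle connections on a closed surface. Such a foliation is minimal. It is also the vertical foliation of a flat structure: choose a simple closed transversal, and give height one to all rectangles of first return, with the singular points at half height. Our track and the dual track of a triangulation both carry this foliation, and both have one complementary region around each marked point, with a cusp for each prong. Hence they have a common splitting \cite[Chapter 2]{PH}. Near $w$, splitting identifies the weight spaces and their lattices and does not change the multicurves. So (2) follows from Corollary \ref{c:density}.
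\end{proof}

\section{Coloring the lifts of a curve}\label{s:colors}

In this section we fix a reference lamination (Section \ref{ss:lamination}), color the lifts of a curve along its leaves (Section \ref{ss:colors}), and study the colors on the three sides of a triangle (Section \ref{ss:polygon}). We write $(a,b)\subset\partial\wS$ for the counterclockwise arc from $a$ to $b$, ordered in this direction.

\subsection{The reference lamination}\label{ss:lamination}
Decompose $\Sigma$ into pairs of pants along simple closed geodesics, the \emph{cuffs}. Cut each pair of pants into two ideal triangles, each with a spike spiraling onto each boundary component. We obtain a lamination $\lambda$ with $3g-3$ cuffs, $6g-6$ spiraling leaves and $4g-4$ triangles. We use the same words for their lifts to $\wS$. In Sections \ref{s:colors}--\ref{s:admissible} a \emph{leaf} always means a leaf of $\lambda$ or of its lift.

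We choose the direction of spiraling as follows. Let $\alpha\subset\wS$ be a cuff with endpoints $a,b$. The leaves that spiral onto $\alpha$ from the side of the arc $(a,b)$ are geodesics $e_n$, $n\in\Z$, that join $b$ to points $x_n\in(a,b)$, with $x_n\to a$ as $n\to+\infty$. We call this sequence a \emph{fan} with \emph{vertex} $b$, and we denote by $T_n$ the triangle between $e_n$ and $e_{n+1}$. The fan on the other side of $\alpha$ has vertex $a$. The stabilizer of $\alpha$ shifts the indices by even numbers, and we fix their parity in a $\Gamma$-invariant way.

\subsection{Colors}\label{ss:colors}
For the rest of the section $\gamma\in\cS_k$ is not a cuff, and a \emph{lift} is a lift of $\gamma$. Lifts are locally finite, and a lift shares no endpoint with a leaf or with another lift.

Let $e$ be a leaf with endpoints $a,b$. A geodesic $\ell$ crossing $e$ has endpoints $x\in(a,b)$ and $y\in(b,a)$. We write $\ell<_e\ell'$ if $x<x'$ and $y<y'$. This is a partial order, and two geodesics crossing $e$ cross each other exactly when they are comparable.

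\begin{defn}
The \emph{color} $c_e(\ell)\in\{1,\dots,k\}$ of a lift $\ell$ crossing $e$ is the largest cardinality of a $<_e$-chain of lifts with top element $\ell$.
\end{defn}

If $\ell$ crosses a cuff $\alpha$, the chains below $\ell$ for the leaf $e_n$ of a fan are the chains below $\ell$ for $\alpha$ whose members cross $e_n$. This is the reason for our choice of spiraling, and it shows that
\begin{equation}\label{e:cuff}
c_{e_n}(\ell)\text{ is non-decreasing in $n$, and equals }c_\alpha(\ell)\text{ for large }n.
\end{equation}

Now let $T\subset\wS$ be a triangle with vertices $\xi_1,\xi_2,\xi_3$ in counterclockwise order, with indices modulo $3$. Put $I_i=(\xi_i,\xi_{i+1})$, and let $c_i$ be the color on the side of $T$ that faces $I_i$. A lift has \emph{type $i$} if its endpoints form a point $(x,y)$ of the rectangle $I_i\times I_{i+1}$. It then cuts off the vertex $\xi_{i+1}$. For points $z=(x,y)$ and $z'=(x',y')$ of the closed rectangle, we say that $z$ \emph{encloses} $z'$ if $x\le x'$ and $y'\le y$. Two lifts of type $i$ either cross, or one encloses the other.

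For $v\le y$, let $F_i(z,v)$ be the largest cardinality of a chain of lifts of type $i$ in $[\xi_i,x]\times[v,y]$. We set
\[
H_i(u,v)=F_i\big((u,\xi_{i+2}),v\big),\qquad G_i(u)=H_i(u,\xi_{i+1}).
\]
For $u<\xi_{i+1}$ only finitely many lifts of type $i$ have $x\le u$. So $G_i$ starts at $0$, is right continuous, and increases by unit steps. For a bounded integer valued function $h$ on $\overline I_{i+1}$, define
\[
M_h(z)=\max_{v\le y}\big(h(v)+F_i(z,v)\big).
\]
Let $\ell$ have type $i$. A chain below $\ell$ for the $i$-th side consists of lifts of type $i$. A chain below $\ell$ for the $(i+1)$-st side consists of lifts of type $i+1$ followed by lifts of type $i$. Therefore
\begin{equation}\label{e:colors}
c_i(\ell)=M_0(\ell)\le M_{G_{i+1}}(\ell)=c_{i+1}(\ell).
\end{equation}

\begin{lemma}\label{l:exchange}
Suppose that $z$ encloses $z'$. For $v\le v'\le y'$ we have
\begin{equation}\label{e:exchange}
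F_i(z,v)+F_i(z',v')\le F_i(z,v')+F_i(z',v).
\end{equation}
If $h'-h$ is non-decreasing, then $(M_{h'}-M_h)(z)\ge(M_{h'}-M_h)(z')$.
\end{lemma}
\begin{proof}
A set of lifts of type $i$ is a chain exactly when it lies on a non-decreasing path in the rectangle. Take optimal paths from $(\xi_i,v)$ to $z$ and from $(\xi_i,v')$ to $z'$. The first joins opposite corners of $[\xi_i,x]\times[v,y]$, and the second crosses this rectangle from left to right, so they meet. Exchanging their tails at a common point gives \eqref{e:exchange}.

For the second claim, let $v$ realize $M_h(z)$ and let $v'$ realize $M_{h'}(z')$. We need $M_h(z)+M_{h'}(z')\le M_{h'}(z)+M_h(z')$. If $v\le v'$ this follows from \eqref{e:exchange}. If $v'\le v$ it follows from $h(v)+h'(v')\le h'(v)+h(v')$.
\end{proof}

In particular $c_{i+1}-c_i$ is at least as large on a lift of type $i$ as on any lift that it encloses. This controls the colors of two lifts along their whole length. The leaves crossed by two given geodesics are linearly ordered, and we call them their \emph{common leaves}.

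\begin{prop}\label{p:monotone}
Let $\ell,\ell'$ be distinct lifts with a common leaf. Orient both towards the same side of it, and suppose that their forward endpoints satisfy $x<x'$. On the common leaves put $\Delta(e)=c_e(\ell')-c_e(\ell)$.
\begin{enumerate}
\item If $\ell$ and $\ell'$ cross, then $\Delta>0$.
\item If they are disjoint, then $\Delta$ is non-decreasing in the forward direction.
\end{enumerate}
\end{prop}
\begin{proof}
In the first case $\ell<_e\ell'$ for every common leaf $e$. In the second case, by \eqref{e:cuff} it suffices to consider a triangle in which both lifts have type $i$. If the forward endpoints are in $I_{i+1}$, then $\ell'$ encloses $\ell$. If they are in $I_i$, then $\ell$ encloses $\ell'$. In both cases the claim is Lemma \ref{l:exchange} with $h=0$ and $h'=G_{i+1}$.
\end{proof}

\subsection{The polygon of a triangle}\label{ss:polygon}
Let $P_T$ be a convex $3k$-gon with vertices
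\[
(1,1),\dots,(1,k),\ (2,1),\dots,(2,k),\ (3,1),\dots,(3,k)
\]
in counterclockwise order. By a \emph{diagonal of type $i$} we mean a segment from $(i,c)$ to $(i+1,c')$ with $c\le c'$. It is \emph{short} if $c=c'$ and \emph{long} otherwise. Among the diagonals at a given vertex, the two short ones are the outermost. By \eqref{e:colors}, a lift $\ell$ of type $i$ determines the diagonal from $(i,c_i(\ell))$ to $(i+1,c_{i+1}(\ell))$. Two diagonals \emph{cross} if their endpoints are distinct and alternate.

Disjoint lifts can determine crossing diagonals. Nevertheless the bound on crossings passes to the polygon.

\begin{prop}\label{p:polygon}
No $k+1$ of the diagonals determined by lifts cross pairwise.
\end{prop}
\begin{proof}
Consider lifts whose diagonals cross pairwise, and suppose that $p_i$ of them have type $i$. If some $p_i$ vanishes, all of them cross one side of $T$ with distinct colors, so there are at most $k$. Assume that all $p_i$ are positive. We will find $p_1+p_2+p_3$ pairwise crossing lifts.

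Let $a_i$ be the largest value of $c_i$ on the chosen lifts of type $i$, and let $u_i$ be the first point with $G_i(u_i)=a_i$. Fix $i$. Since the diagonals cross, the chosen lifts of type $i$ can be numbered $\ell_1,\dots,\ell_{p_i}$ so that $c_i$ and $c_{i+1}$ both increase strictly, and $c_{i+1}(\ell_1)>a_{i+1}$. Put $h=\min(G_{i+1},a_{i+1})$.

We first show that
\begin{equation}\label{e:M}
M_h(\ell_{p_i})\ge a_{i+1}+p_i.
\end{equation}
Let $v$ realize $M_{G_{i+1}}(\ell_1)>a_{i+1}$. Either $h(v)=G_{i+1}(v)$, or $h(v)=a_{i+1}$, and in any case $F_i(\ell_1,v)\ge1$. Thus $M_h(\ell_1)>a_{i+1}$. It remains to see that $M_h(\ell_{s+1})>M_h(\ell_s)$. If the two lifts cross, then $\ell_{s+1}$ is above $\ell_s$ and this is clear. If $\ell_{s+1}$ encloses $\ell_s$, Lemma \ref{l:exchange} for the pair $0,h$ gives
\[
M_h(\ell_{s+1})-M_h(\ell_s)\ge c_i(\ell_{s+1})-c_i(\ell_s)>0.
\]
If $\ell_s$ encloses $\ell_{s+1}$, the same lemma for the pair $h,G_{i+1}$ gives this inequality with $c_{i+1}$ in place of $c_i$. This proves \eqref{e:M}.

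The point $z=(u_i,\xi_{i+2})$ encloses $\ell_{p_i}$, because $c_i(\ell_{p_i})=a_i$. By Lemma \ref{l:exchange} and \eqref{e:M} we get $(M_h-M_0)(z)\ge p_i+a_{i+1}-a_i$. As $h$ is constant from $u_{i+1}$ on, $M_h(z)$ is realized at a point $v_{i+1}\le u_{i+1}$, where $h=G_{i+1}$. Hence
\[
G_{i+1}(v_{i+1})+H_i(u_i,v_{i+1})-G_i(u_i)\ge p_i+a_{i+1}-a_i .
\]
This defines $v_1,v_2,v_3$. By \eqref{e:exchange}, the function $u\mapsto H_i(u,v_{i+1})-G_i(u)$ is non-increasing, so we may replace $u_i$ by $v_i$ in the last inequality. Adding the three inequalities, we obtain
\[
H_1(v_1,v_2)+H_2(v_2,v_3)+H_3(v_3,v_1)\ge p_1+p_2+p_3.
\]
Choose three chains that realize the left hand side. In the arc $I_{i+1}$, the chain of type $i+1$ has its endpoints before $v_{i+1}$ and the chain of type $i$ has its endpoints after $v_{i+1}$. So all these lifts cross pairwise, and there are at most $k$ of them.
\end{proof}

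\begin{cor}\label{c:long}
A set of diagonals of $P_T$ with no $k+1$ pairwise crossing members contains at most $k(k-1)$ long diagonals.
\end{cor}
\begin{proof}
Capoyleas and Pach \cite{CP} proved that a set of chords of a convex $n$-gon, $n\ge2k+1$, with no $k+1$ pairwise crossing members has at most $k(2n-2k-1)$ elements. The $kn$ chords that span at most $k$ sides belong to no such crossing, so they can be added to our set, and none of them is a long diagonal. For $n=3k$ this leaves $k(4k-1)-3k^2=k(k-1)$.
\end{proof}

\section{Train track coordinates}\label{s:coordinates}

We now turn the colors into weights. We define the tracks in Section \ref{ss:T}, describe their strands in Section \ref{ss:strands}, and construct $w(\gamma)$ in Section \ref{ss:weight}.

\subsection{Reduced tracks}\label{ss:T}
We define a track $\cT\to\Sigma$. It has a switch $(e,j)$ for each leaf $e\subset\Sigma$ and each color $1\le j\le k$, mapped to a fixed point of $e$. The two sides of the switch correspond to the two sides of $e$. There are three kinds of branches.
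\begin{itemize}
\item For each triangle $T$, each diagonal of $P_T$ is a branch that crosses $T$. At a switch these branches are ordered as the diagonals are ordered at a vertex of $P_T$.
\item For each side of a cuff $\alpha$, with fan $(e_n)$, and each color $j$, there is an \emph{exit} from $(e_0,j)$ to $(\alpha,j)$, which crosses the leaves $e_n$ with $n>0$. It leaves $(e_0,j)$ on the side of $T_0$, in the position closest to the vertex of the fan. In $\wS$ there is an exit at $e_n$ for every even $n$.
\item At $(\alpha,j)$ there are two \emph{loops} around $\alpha$, the usual left and right twisting branches of a Dehn--Thurston track.
\end{itemize}
For an integral weight, the strands that arrive at a cuff of $\wS$ through the exits of color $j$ on one side are linearly ordered, and indexed by $\Z$ if there are any. Giving weight $t\ge0$ to one of the two loops matches the two sides by the shift $t$ or $-t$. Thus every order preserving matching is realized using at most one loop.

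\begin{defn}
A connected subtrack $\tau\subset\cT$ is \emph{reduced} if the following hold.
\begin{enumerate}[label=(R\arabic*)]
\item In each triangle, no $k+1$ diagonals of $\tau$ cross pairwise.
\item For each fan and each color, $\tau$ omits at least one of the two short diagonals of this color that cut off the vertex of the fan in $T_0$ and in $T_1$.
\item At each switch on a cuff, $\tau$ contains at most one loop, and it does so only if it contains the two exits.
\end{enumerate}
\end{defn}

\begin{prop}\label{p:dimension}
If $\tau$ is reduced, then $\dim W(\tau)\le d$.
\end{prop}
\begin{proof}
Put $m=2g-2$. Enlarge $\tau$ by adding all short diagonals, all exits, and a loop at each switch on a cuff that has none. By Corollary \ref{c:long}, the enlarged track has at most
\[
2mk(k-1)+6mk+3mk+\tfrac32mk
\]
branches. It has $3mk+\frac32mk$ switches.

The switch conditions are independent. Indeed, consider a linear relation among them. Let $f_1,f_2,f_3$ be the coefficients of the three switches of color $j$ on the sides of a triangle, with signs chosen so that the side of the triangle counts positively. The three short diagonals give $f_i+f_{i+1}=0$, so all $f_i$ vanish. The exits then show that the coefficients of the switches on cuffs vanish too. So the enlarged track has dimension at most $2mk(k-1)+6mk$.

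By (R2), for each of the $3m$ sides of cuffs and each color, the weight of one of two short diagonals vanishes on $W(\tau)$. These $3mk$ conditions are independent, because each pair of diagonals forms a closed train path, and different pairs are disjoint. Hence $\dim W(\tau)\le 2mk(k-1)+3mk=d$.
\end{proof}

\subsection{Strands as colored geodesics}\label{ss:strands}
Let $w$ be a positive weight on a reduced track. By (R3) no strand stays in a loop forever. A strand determines a sequence of leaves, each with a color, which we call its \emph{itinerary}. When the strand crosses a cuff through exits of color $j$, we include in the itinerary the cuff and all leaves of the two fans beyond the exits, with color $j$. We regard the triangles between them as crossed along short diagonals.

\begin{lemma}\label{l:taut}
The itinerary of a strand is the set of leaves crossed by a geodesic that has no endpoint in common with a leaf. The cone of positive weights on a reduced track is taut.
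\end{lemma}
\begin{proof}
The leaves in an itinerary are nested. While a strand follows diagonals that cut off the same vertex, its color is monotone, and by (R2) it changes at least every second step. So a strand follows fewer than $2k$ such diagonals in a row. In particular neither end of the itinerary stays in a fan. A nested sequence of leaves that converges to a leaf, or to an endpoint of a leaf, eventually lies in a fan. This proves the first claim.

Let $\ell$ be the resulting geodesic. Suppose that $\ell$ cuts off different endpoints of a spiraling leaf $e$ in the two adjacent triangles. Then it crosses two opposite sides of the ideal quadrilateral that they form, so it passes at bounded distance from the switches on $e$. By the previous paragraph, every switch of the strand on a spiraling leaf is at most $2k$ steps away from such a leaf. The switches that the strand visits on a cuff lie between the ends of two exits, so by convexity they are also close to $\ell$. Finally, a strand visits no switch twice.
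\end{proof}

We do not distinguish between a strand and this geodesic, together with its colors. If strands $\ell_m$ converge to a strand $\ell$, and leaves $e_m$ converge to a leaf $e$ crossed by $\ell$, then the color of $\ell_m$ on $e_m$ is eventually the color of $\ell$ on $e$.

\begin{lemma}\label{l:planar}
Let $\ell<_e\ell'$ be strands of an integral weight with the same color on $e$. Then there is a common leaf on which the color of $\ell$ is larger than that of $\ell'$.
\end{lemma}
\begin{proof}
The lifted components of the multicurve with color $j$ on a leaf are linearly ordered along it. On a cuff we have described this order above. On a spiraling leaf, the components that pass through the switch are ordered by their position there. The others cross the leaf beyond their exit in a fan. They are placed closer to the vertex of this fan, in the order in which they cross the cuff. By the construction of $\cT$, the order of two components is preserved while they follow the same diagonals. When they take different diagonals, the one on the left takes the diagonal on the left.

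The relation $\ell<_e\ell'$ means that the endpoint of $\ell'$ is to the left of that of $\ell$, in both directions of travel. Travel from $e$ in the direction in which $\ell$ is on the left in the order just defined, until the two strands take different diagonals. They cannot leave this triangle through different sides, as then $\ell$ would end on the left. So they leave through the same side, and there the diagonal on the left has the larger color.
\end{proof}

\subsection{The weight of a curve}\label{ss:weight}
Let $\gamma\in\cS_k$ be different from the cuffs. We assign to each lift $\ell$ a train path in $\wt\cT$. If $\ell$ crosses a cuff $\alpha$ and $(e_n)$ is one of its fans, let $N(\ell)$ be the smallest even $n$ such that $\ell$ crosses $e_n$ with color $c_\alpha(\ell)$. It exists by \eqref{e:cuff}. The path takes the exit at $e_{N(\ell)}$, runs along $\alpha$ without backtracking to the corresponding exit of the other fan, and takes it. In all the remaining triangles it follows the diagonal determined by $\ell$. These paths are $\Gamma$-equivariant and project to a closed train path homotopic to $\gamma$. We let $w(\gamma)$ be the weight that counts its branches.

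\begin{prop}\label{p:weight}
The support of $w(\gamma)$ is reduced. The weight $w(\gamma)$ is connected, and its strands are the lifts of $\gamma$ with the colors $c_e$.
\end{prop}
\begin{proof}
The lifts whose paths go through a switch $(e,j)$ on a spiraling leaf are pairwise disjoint, so they are ordered along $e$. By Proposition \ref{p:monotone}(2), this order agrees with the order of their diagonals in both adjacent triangles.

Consider a fan with vertex $\xi$, and a lift $\ell$ whose color is constant on the leaves $e_n$ with $n\ge N$. Let $\ell'$ be a lift that crosses $e_N$ or the cuff, is disjoint from $\ell$, and is closer to $\xi$. Then $\ell$ encloses $\ell'$ in all triangles $T_n$ with $n\ge N$. By \eqref{e:colors} and Lemma \ref{l:exchange}, the color of $\ell'$ is also constant for $n\ge N$. This has two consequences. The lifts that take an exit are the ones closest to $\xi$ at their switch. Moreover the lifts of color $j$ on a cuff, which are pairwise disjoint, cross it in the order of their exits. So the two sides of the cuff are matched by a shift, and only one loop is used.

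Thus the paths fit together exactly as the leaves of the foliated surface of $w(\gamma)$ do. This proves the last sentence of the statement and (R3). Condition (R1) is Proposition \ref{p:polygon}.

Suppose that (R2) fails for a fan with vertex $\xi$ and a color $j$. Let $\ell$ be the lift closest to $\xi$ among the finitely many whose paths go through $(e_1,j)$. It follows the short diagonals at $\xi$ in $T_0$ and $T_1$, and it is also the closest to $\xi$ at $(e_2,j)$. If the exit of color $j$ has positive weight, $\ell$ takes it. Then $N(\ell)=2$ although $c_{e_0}(\ell)=j$, against the definition of $N(\ell)$. If the exit has weight zero, then $\ell$ follows the short diagonals in $T_2,T_3,\dots$ and never takes an exit, which is impossible as well.
\end{proof}

Propositions \ref{p:dimension} and \ref{p:weight}, together with Lemma \ref{l:taut} and \eqref{e:length}, prove Theorem \ref{thm:charts}(1). Since $\mu_{w(\gamma)}=\gamma$, the map $\gamma\mapsto w(\gamma)$ is injective.

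\section{Admissible weights}\label{s:admissible}

We call a weight on a reduced track $\tau$ \emph{admissible} if it is positive and of the form $w(\gamma)$. Admissibility involves pairs of strands that may run together for an arbitrarily long time. In this section we show that it is nevertheless stable near generic weights.

\begin{prop}\label{p:open}
Let $w$ be a generic minimal weight on a reduced track, which is a limit of multiples of admissible weights. Then every connected integral weight in a conical neighborhood of $w$ is admissible.
\end{prop}

Theorem \ref{thm:charts}(2) follows from this and Proposition \ref{p:density}. We fix such a weight $w$, study its own strands in Section \ref{ss:limit}, and pass to nearby weights in Section \ref{ss:nearby}.

\subsection{The strands of the limit}\label{ss:limit}
By Lemma \ref{l:stable} and Proposition \ref{p:weight}, any finite set of strands of $w$ can be \emph{approximated by lifts} of a single curve in $\cS_k$. The approximation can be chosen to preserve the colors on any finite set of leaves, and all strict inequalities between endpoints.

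We also use the following compactness property. Let $w_m\to w$, and let $\ell_m$ be a strand of $w_m$ that crosses a leaf $e_m$. After translating by $\Gamma$ and passing to a subsequence, they converge to a strand $\ell$ of $w$ and a leaf $e$ that meet. By Lemma \ref{l:taut}, $\ell$ crosses $e$. If a strand $\ell'_m$ crosses both $e_m$ and $\ell_m$, it therefore meets a fixed compact set, and it subconverges to a strand of $w$ that crosses $e$.

\begin{lemma}\label{l:merge}
If two strands of $w$ share an endpoint, they have the same color on all common leaves close enough to this endpoint.
\end{lemma}
\begin{proof}
The endpoint is not an endpoint of a leaf, so the two strands eventually cross the same leaves. For two lifts of a curve in $\cS_k$, the sign of the difference of the colors is monotone along the common leaves, by Proposition \ref{p:monotone}. Approximating by lifts, the same holds for our two strands. So this sign is eventually constant. If it were not zero, one half of one strand would avoid the largest color that occurs in $\tau$. This contradicts minimality.
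\end{proof}

\begin{lemma}\label{l:below}
If a strand $\ell$ of $w$ has color $j>1$ on a leaf $e$, there is a strand $\ell'<_e\ell$ of $w$ with color $j-1$ on $e$.
\end{lemma}
\begin{proof}
Write $\ell$ as a limit of strands $\ell_m$ of admissible weights whose multiples converge to $w$. By the definition of $c_e$ there are strands $\ell'_m<_e\ell_m$ of color $j-1$ on $e$. They subconverge to a strand $\ell'$ of $w$. If $\ell'$ shared an endpoint with $\ell$, then by Lemma \ref{l:merge} the lifts $\ell_m$ and $\ell_m'$ would have the same color on some leaf for large $m$. This is impossible as they cross. Hence $\ell'<_e\ell$.
\end{proof}

\subsection{Nearby weights and the proof of Proposition \ref{p:open}}\label{ss:nearby}

\begin{lemma}\label{l:abc}
The strands of every integral weight in a conical neighborhood of $w$ have the following properties.
\begin{enumerate}[label=(\alph*)]
\item If $\ell<_e\ell'$, the color of $\ell$ on $e$ is smaller than that of $\ell'$.
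\item If $\ell$ has color $j>1$ on $e$, some strand $\ell'<_e\ell$ has color $j-1$ on $e$.
\item No $k+1$ strands cross pairwise.
\end{enumerate}
\end{lemma}
\begin{proof}
In each case we assume that the property fails for multiples $w_m\to w$ of integral weights.

(a) By Lemma \ref{l:planar} there are strands $\ell_m<_{e_m}\ell'_m$ such that $\ell_m$ has the strictly larger color on $e_m$. Pass to limits $e,\ell,\ell'$, and let $\Delta$ be the color of $\ell'$ minus the color of $\ell$. Then $\Delta(e)<0$. By Lemma \ref{l:merge}, on each of the two sides of $e$,
\begin{equation}\label{e:alternative}
\begin{gathered}
\text{either the endpoint of $\ell$ strictly precedes that of $\ell'$,}\\
\text{or $\Delta$ vanishes on some common leaf on this side.}
\end{gathered}
\end{equation}
Approximating, we find two lifts of a curve in $\cS_k$ with $\Delta(e)<0$ that satisfy \eqref{e:alternative} on both sides. As $\Delta(e)<0$, they do not satisfy $\ell<_e\ell'$. So on one side the endpoint of $\ell'$ precedes that of $\ell$. Whether or not the lifts cross, Proposition \ref{p:monotone} shows that $\Delta$ stays negative on this side. This contradicts \eqref{e:alternative}.

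(b) Let $(e,\ell)$ be a limit of pairs $(e_m,\ell_m)$ for which (b) fails. Take $\ell'$ from Lemma \ref{l:below}, and approximate it by strands $\ell'_m$ of $w_m$. For large $m$ we have $\ell_m'<_{e_m}\ell_m$, and $\ell'_m$ has color $j-1$ on $e_m$. This is a contradiction.

(c) Take $k+1$ pairwise crossing strands of $w_m$. If two of them converge, their limits share no endpoint, by Lemma \ref{l:merge} and (a). Translate so that the first two meet in a fixed compact set. They subconverge to crossing strands of $w$. All the others cross these two, so they subconverge as well. We obtain $k+1$ pairwise crossing strands of $w$. Approximating them by lifts of a curve in $\cS_k$ gives a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:open}]
Let $w'$ be a connected integral weight in the neighborhood of Lemma \ref{l:abc}. The geodesics of its strands are the lifts of a curve $\gamma$, which is not a cuff by Lemma \ref{l:taut}. By (c) we have $\gamma\in\cS_k$. By (a) the color of a strand on a leaf $e$ is at least $c_e$, and by (b) it is at most $c_e$.

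A strand that takes an exit at $e_N$ cannot have the same color on $e_{N-2}$, by (R2). So it takes the exits prescribed in Section \ref{ss:weight}, and it is the train path assigned there to its geodesic. It follows that the closed train path of $w'$ is a power of that of $\gamma$. It is followed by a simple closed curve on an oriented surface that retracts to $\tau$, so it is not a proper power. Hence $w'=w(\gamma)$.
\end{proof}

\section{Multi-foliations and the limit measure}\label{s:measure}

It remains to show that the exponent $d$ is attained. We do so in Section \ref{ss:multi} by deforming a multi-foliation, and we conclude in Section \ref{ss:proofs}.

\subsection{Curves near a multi-foliation}\label{ss:multi}
Endow $\Sigma$ with a $1/2k$-translation structure whose cone angles all equal $2\pi+\pi/k$. Such structures are given by holomorphic $2k$-differentials with simple zeros, and they have $V=2k(2g-2)$ cone points. A direction determines $k$ tangent lines at every regular point, at angles $\pi/k$ from each other. These are the tangent lines of the \emph{multi-foliation} of \cite{PS}. We assume that no saddle connection is tangent to them, which excludes countably many directions.

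The pairs formed by a point and one of its $k$ lines form a branched cover $Y\to\Sigma$ of degree $k$. It is connected, since the monodromy around a cone point permutes the lines cyclically. It is a half-translation surface, whose vertical foliation $\cF$ projects to the multi-foliation. This foliation has no saddle connections, so it is minimal.

Triangulate $\Sigma$ by saddle connections, and lift the triangulation to $Y$. Let $\sigma\to\Sigma$ be the dual track, and let $w_0$ be the weight of $\cF$. A weight is given by one width for each edge, subject to one relation for each triangle. On $\Sigma$ the number of edges exceeds the number of triangles by $V+2g-2$. Therefore
\begin{equation}\label{e:dim}
\dim W(\sigma)\ge k(V+2g-2)=d.
\end{equation}

\begin{lemma}\label{l:perturb}
Every connected integral weight in a conical neighborhood of $w_0$ represents a curve in $\cS_k$.
\end{lemma}
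\begin{proof}
A weight $w$ determines a linear form in each triangle of $Y$, with the given widths on the edges. The kernels of these forms define a piecewise linear measured foliation of $Y$. If the ray of $w$ is close to that of $w_0$, its leaves are transverse to the edges and make an angle less than $\pi/2k$ with the vertical. The simple closed curve of $w$ is a leaf that avoids the cone points. Project it to $\Sigma$, and call its lifts to $\wS$ \emph{lines}.

Consider a simple closed polygon made of arcs of lines. By the Gauss--Bonnet formula its total turning is at least $2\pi$. Round the direction of each straight segment to the nearest direction of the multi-foliation. The rounding errors cancel in the total turning, and the rounded turning along a line is zero. So, if the rounded interior angles at the corners are $a_s\pi/k$, then
\begin{equation}\label{e:GB}
\sum_s(k-a_s)\ge 2k .
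\end{equation}
Here $a_s\ge1$, because two arcs through a point with the same rounded tangent line come from the same leaf in $Y$. Hence a polygon has at least three corners. It follows that the projected curve is essential, that lines are embedded, and that two lines meet at most once.

The projected curve is also primitive. Suppose that it represents $\delta^r$ with $r\ge2$, and let $\ell$ be a line invariant under $\delta^r$. Then $\delta\ell\ne\ell$, since otherwise the closed leaf in $Y$ would be run through $r$ times. The lines $\ell$ and $\delta\ell$ are disjoint, as one intersection would give infinitely many. So $\delta$ moves $\ell$ strictly to one side, which is incompatible with $\delta^r\ell=\ell$.

Suppose finally that lines $\ell_0,\dots,\ell_k$ have endpoints $x_0,\dots,x_k,y_0,\dots,y_k$ in counterclockwise order. For $r<s$ let $a_{rs}\pi/k$ be the rounded angle at $\ell_r\cap\ell_s$ between the rays towards $x_r$ and $x_s$, so that $1\le a_{rs}\le k-1$. For $r<s<t$, the triangle bounded by the three lines has rounded angles $a_{rs}$, $a_{st}$ and $k-a_{rt}$, in units of $\pi/k$. So \eqref{e:GB} gives $a_{rt}\ge a_{rs}+a_{st}$. This also holds, with equality, if the three lines are concurrent. It follows that $a_{0k}\ge k$, a contradiction.
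\end{proof}

\begin{lemma}\label{l:injective}
A conical neighborhood of $w_0$ is taut, and different connected integral weights in it represent different curves.
\end{lemma}
\begin{proof}
The band of leaves that follow a finite train path can shrink to width zero only along a saddle connection. So the conclusion of Lemma \ref{l:stable} holds at $w_0$, even if $w_0$ is not generic.

The strands of $w_0$ correspond to the regular leaves of the multi-foliation in $\wS$, and to the leaves that pass through one cone point with angle $\pi$ on one side. These are geodesics of the flat metric, which is CAT(0), and different strands give different geodesics. They also have different pairs of endpoints. Otherwise they would bound a flat strip, against the minimality of $\cF$.

For $w$ close to $w_0$, all subpaths of a given length of the strands of $w$ are subpaths of strands of $w_0$. By the local-to-global principle in $\wS$, the strands of $w$ are uniform quasi-geodesics that visit no switch twice. This proves tautness.

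Suppose that arbitrarily close to the ray of $w_0$ there are two different connected weights that represent the same curve. Then they have different strands with the same endpoints. After translating by $\Gamma$ and passing to a subsequence, one of these strands contains a fixed branch of $\wt\sigma$ and the other does not. In the limit we get two different strands of $w_0$ with the same endpoints, a contradiction.
\end{proof}

The current $\mu_{w_0}$ is the transverse measure on the leaves of the multi-foliation. Up to a constant factor it is the multi-foliation current of \cite{PS}.

\subsection{Proofs of the main results}\label{ss:proofs}

\begin{proof}[Proof of Theorem \ref{thm:measure}]
Let $f$ be a continuous function with compact support on $\cC(\Sigma)$. By Proposition \ref{p:weight},
\[
\sum_{\gamma\in\cS_k}f(\gamma/L)=O(1)+\sum_{\tau}\ \sum_{w\text{ admissible on }\tau}f(\mu_{w/L}),
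\]
where $\tau$ ranges over the finitely many reduced tracks. On the positive cone of $\tau$, the function $w\mapsto f(\mu_w)$ is bounded and continuous, and its support is bounded by \eqref{e:length}. So the tracks of dimension less than $d$ contribute $O(L^{d-1})$. By Proposition \ref{p:dimension} all other tracks have dimension $d$.

Let $\tau$ have dimension $d$. By Propositions \ref{p:density} and \ref{p:open}, every generic weight has an open conical neighborhood in which the admissible weights have a density. These densities define a locally constant function $\rho_\tau\in[0,1]$ on an open set of full measure. The rescaled counting measures of admissible weights are dominated by those of the whole lattice, which converge to $\Leb$. So no mass concentrates on the complement of this open set, and
\begin{equation}\label{e:measure}
\lim_{L\to\infty}L^{-d}\sum_{\gamma\in\cS_k}f(\gamma/L)=\sum_{\dim W(\tau)=d}\ \int_{w>0}f(\mu_w)\,\rho_\tau(w)\,dw .
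\end{equation}
This defines the Radon measure $\fm_k$. Part (1) holds because $\cS_k$ is invariant under the mapping class group and the limit exists.

The first assertion of (2) holds because crossing free currents form a closed cone. For the second, let $K$ be a compact neighborhood of $\mu_{w_0}$. Choose a small open neighborhood $U$ of $w_0$ with $\mu_w\in K$ for all $w\in U$. By Corollary \ref{c:density} and \eqref{e:dim}, there is $c>0$ such that $LU$ contains at least $cL^d$ connected integral weights for all large $L$. By Lemmas \ref{l:perturb} and \ref{l:injective} they represent distinct curves $\gamma\in\cS_k$, and $\gamma/L\in K$. Hence $\fm_k(K)\ge c$. In particular $\fm_k\ne0$.

For (3), let $k\ge2$. A reduced track that uses only the color $1$ has dimension at most $6g-6<d$, by Proposition \ref{p:dimension} for $k=1$. So every track in \eqref{e:measure} uses a larger color. If $w$ is generic and $\rho_\tau(w)>0$, then $w$ satisfies the hypotheses of Proposition \ref{p:open}. By Lemma \ref{l:below}, two of its strands cross. Their geodesics lie in the support of $\mu_w$, so $i(\mu_w,\mu_w)>0$.
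\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:count}]
The set $B=\{\mu\mid i(\nu,\mu)\le1\}$ is compact, and its multiples exhaust $\cC(\Sigma)$. Since $\fm_k$ is non-zero and homogeneous, we have $0<\fm_k(B)<\infty$, and the boundary of $B$ has measure zero. Theorem \ref{thm:measure} then gives
\[
\lim_{L\to\infty}L^{-d}\,\#\{\gamma\in\cS_k\mid i(\nu,\gamma)\le L\}=\fm_k(B)=:c_k(\nu).\qedhere
\]
\end{proof}

\end{document}
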